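\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,geometry,hyperref}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dvol}{dvol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\miso}{m_{\mathrm{iso}}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Stability of Euclidean 3-space without asymptotic flatness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a version of the Dong--Song stability theorem in which the ADM mass is replaced by an isoperimetric deficit above a finite scale. Let $M$ be a complete one-ended $3$-manifold with nonnegative scalar curvature, infinite volume and $b_1=0$. Suppose that regions of volume at least $L^3$ satisfy the Euclidean isoperimetric inequality up to a small relative error $m/L$. Then around every point, at scale $L$, the manifold is quantitatively close to $\R^3$ in the measured Gromov--Hausdorff sense, after removing a set with boundary area $O(m^2)$. No asymptotics are assumed, and the total mass may be infinite. Letting $L\to\infty$, we obtain the Huisken--Ilmanen stability statement for Huisken's isoperimetric mass, with a quadratic area bound, for any isolated end with finite first Betti number.
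\end{abstract}
\maketitle

\section{Introduction}

The Positive Mass Theorem \cite{SY79,Wit81} says that a complete asymptotically flat $3$-manifold with nonnegative scalar curvature has nonnegative ADM mass, and that only Euclidean space has mass zero. Small mass does not force Gromov--Hausdorff closeness to $\R^3$, because thin wells and thin shortcuts \cite{KX23} cost almost no mass. Huisken and Ilmanen \cite[Section 9]{HI01} conjectured that closeness holds once a set with small boundary area is removed.

Dong and Song \cite{DS25} proved this conjecture. If the masses $m_i>0$ tend to $0$, they find sets $Z_i$ with $\Area(\partial Z_i)\le m_i^2/\xi(m_i)$, where $\xi$ is any prescribed positive continuous function tending to $0$ at $0$. The complements, with their length metrics, converge to $\R^3$ in the pointed measured Gromov--Hausdorff topology for all basepoints. Wang and Zhang \cite{WZ26} recently extended the convergence statement to all dimensions.

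Both proofs solve an elliptic equation with data given by the chart at infinity. Our aim is to show that in dimension $3$ neither this chart nor a finite total mass is needed. A small isoperimetric deficit above one finite scale is enough.

For a compact smooth domain $\Omega$ in a $3$-manifold $M$, define the volume radius and the area radius by
$$\Vol(\Omega)=\tfrac{4\pi}{3}r_V(\Omega)^3,\qquad \Area(\partial\Omega)=4\pi r_A(\Omega)^2 .$$
The part of $\partial \Omega$ lying on $\partial M$ is not counted. The \emph{mass at scale $L$} is
$$\mathfrak m(L):=2L\,\sup\Big\{1-\frac{r_A(\Omega)}{r_V(\Omega)}:\ r_V(\Omega)\ge L\Big\}.$$
It is a finite-scale form of Huisken's isoperimetric mass \cite{Hui06},
$$\miso(M):=\inf_{K\text{ compact}}\ \sup_{\Omega\supset K}\ \frac{2}{\Area(\partial\Omega)}\Big(\Vol(\Omega)-\frac{\Area(\partial\Omega)^{3/2}}{6\sqrt\pi}\Big).$$
Indeed, if $m>\max(\miso,0)$, then $\mathfrak m(L)\le m$ for all large $L$ (Lemma \ref{finite mass}). For an asymptotically flat end with nonnegative scalar curvature, $\miso$ is the ADM mass \cite[Theorem 3]{JL19}, \cite[Theorem 1.4]{BFM25}.

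We call $(M,g)$ an \emph{exterior manifold} if it is a complete connected $3$-manifold with one end, infinite volume and scalar curvature $R\ge0$, such that
\begin{itemize}
\item $\partial M$ is compact, possibly empty, with outward mean curvature $H\ge0$;
\item every compact connected two-sided properly embedded surface separates $M$. This holds if $b_1(M)=0$.
\end{itemize}
The exterior regions used in \cite{DS25} are examples. Geodesic balls are distorted by shortcuts, so we use instead the \emph{Green balls}
$$B_p(t):=\{G(p,\cdot)>1/t\}.$$
Here $G\sim1/d$ is the minimal positive Neumann Green function, which exists under the hypothesis below. We write $\hat d$ for the length metric of a subset, $\BB(L)$ for the Euclidean ball of radius $L$, and $|A|$ for Lebesgue measure. Our main result is the following.

\begin{thm}\label{main}
There is a universal constant $C$ with the following property. Let $(M,g)$ be an exterior manifold with $\mathfrak m(L)\le m$, where $0<m\le L/C$. Then for every interior point $p$ there are a closed connected domain $W\subset M$ and a $C^2$ map $\uu:W\to\overline{\BB}(L)$ such that:
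\begin{enumerate}
\item the symmetric difference of $W$ and $B_p(L)$ has volume at most $C(m/L)^{3/7}L^3$;
\item $\partial W\cap\{|\uu|<L\}$ is smooth and has area at most $Cm^2$;
\item for all $\eps\in(0,1)$ and $x,y\in W$,
$$\big|\hat d(x,y)-|\uu(x)-\uu(y)|\big|\le\eps|\uu(x)-\uu(y)|+Cm\eps^{-12};$$
\item for all $\eps\in(0,1)$ and all Borel sets $A\subset\BB(L)$,
$$\big|\Vol(\uu^{-1}(A))-|A|\big|\le\eps|A|+Cm^3\eps^{-6}.$$
\end{enumerate}
\end{thm}

The estimates (2)--(4) do not involve $L$, and we can let $L\to\infty$. In this limit most of the topological hypotheses can be dropped. An \emph{isolated end} is a component $\mathscr E$ of the complement of a compact connected smooth domain such that $\overline{\mathscr E}$ has exactly one end.

\begin{thm}\label{global}
Let $(M,g)$ be a complete connected orientable $3$-manifold without boundary, with $R\ge0$. Let $\mathscr E$ be an isolated end with $b_1(\mathscr E)<\infty$ and $\miso(\overline{\mathscr E})\le m$, where $0<m<\infty$. Then there is an open set $Z$ with smooth boundary such that
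$$\Area(\partial Z)\le Cm^2,\qquad \Vol(Z\cap\mathscr E)<\infty,\qquad M\setminus(Z\cup\mathscr E)\text{ is bounded},$$
and a map $\uu:W=M\setminus Z\to\R^3$ satisfying (3) and (4) with $L=\infty$. The constant $C$ is universal.
\end{thm}

\begin{cor}\label{sequences}
\begin{enumerate}
\item[(a)] Let $(M_i,g_i,\mathscr E_i)$ be as in Theorem \ref{global}, with $m_i\to0$. Then $(M_i\setminus Z_i,\hat d,x_i)\to(\R^3,d_{\mathrm{Eucl}},0)$ in the pointed measured Gromov--Hausdorff topology, for all basepoints $x_i\in M_i\setminus Z_i$.
\item[(b)] Let $M_i$ be exterior manifolds in which $r_A\ge(1-\delta_i)r_V$ for all regions with $r_V\ge1$, where $0<\delta_i\to0$. For large $i$, Theorem \ref{main} applies with $L_i=\delta_i^{-1/2}$ and $m_i=2\delta_i^{1/2}$. The resulting domains $(W_i,\hat d,x_i)$ converge to $\R^3$ in the same sense whenever $L_i-|\uu_i(x_i)|\to\infty$.
\end{enumerate}
\end{cor}

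For an asymptotically flat end, $Z$ can be taken disjoint from a neighborhood of infinity in $\mathscr E$ (Remark \ref{AF}). We thus recover the main theorem of \cite{DS25}, without the loss $\xi$. Part (b) covers manifolds that are not asymptotically flat in any sense. The simplest are smoothed cones with small angle deficit, for which $\miso=+\infty$.

The exponent $2$ is optimal: in the two-ended Schwarzschild space, the conditions on $Z$ force $\Area(\partial Z)\ge16\pi m^2$. We do not obtain the constant $16\pi$ that Ilmanen proposed for the ADM mass (see \cite{DS25}), and we have not optimized the powers of $\eps$.

The hypothesis $b_1(\mathscr E)<\infty$ cannot be removed. Give $\#_4(S^2\times S^1)$ a metric with $R>0$. Its $\mathbb Z^4$-cover has one end, and large regions satisfy $\Vol\le c\Area^{4/3}$, so $\miso=-\infty$. But balls of a fixed small radius have uniformly less than Euclidean volume, so no sequence of subdomains converges to $\R^3$ in the measured sense. For the same reason, $\mathbb H^2\times S^2(\frac12)$ shows that the direct analogue fails in dimension $4$.

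Benatti, Fogagnolo and Mazzieri \cite{BFM25} proved positivity and rigidity for $\miso$ without asymptotic flatness, assuming that a proper inverse mean curvature flow exists. Comparisons between isoperimetric and capacitary masses, on which we model the proof of Proposition \ref{green}, appear in \cite{Jau20,BFM23,Ben25}. Theorem \ref{main} may be read as a scalar curvature counterpart of Colding's volume stability theorem \cite{Col97}. Lee, Naber and Neumayer \cite{LNN23} proved $d_p$-closeness to Euclidean space under an entropy bound at all small scales. Here there is no isoperimetric or entropy assumption below the scale $L$.

\subsection*{Outline of proof}
Put $\rho_p:=1/G(p,\cdot)$. Section \ref{sec green} shows that $\nabla^2(\rho_p^2/2)$ is close to $g$ in an integral sense, with an error linear in $m$. This rests on the monotonicity formulas of Agostiniani--Mazzieri--Oronzio \cite{AMO24} and Munteanu--Wang \cite{MW23}; see also \cite{CM25}. We need them for level sets that may be noncompact, so we include a proof.

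As in cone splitting \cite{CC96}, the differences $\rho_p^2-\rho_q^2$ are then almost affine. The main difficulty, treated in Section \ref{sec charts}, is to find three independent ones. We have no Harnack inequality, so we do not know a priori where the Green balls of a given pole lie. Instead we use the minimum principle in the \emph{pole} variable. If the poles spanned only a plane, a circle would shield its center, although a circle in $\R^3$ has zero capacity.

Section \ref{sec GH} carries out the excision. The capacity argument, the averaging over segments and the use of thin tubes are adapted from \cite{DS25}. To reach the bound $Cm^2$, we cut at all distortion thresholds at once, sparing a few small balls at each threshold. Section \ref{sec ends} treats general ends.

\section{Preliminaries}

\subsection{Notations}
The letters $C,c$ denote universal positive constants, which may change from line to line. We put $\omega:=4\pi/3$ and $[x]:=\min(1,\max(0,x))$. The \emph{energy} of a function $\varphi$ is $\int|\nabla\varphi|^2$.

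A complete manifold has compactly supported cutoffs $\chi_k\to1$ with $\sup|\nabla\chi_k|\to0$. We use them, often tacitly, to integrate by parts on closed sets of finite volume.

\subsection{Isoperimetric inequalities}
In this subsection $M$ is any complete connected noncompact $3$-manifold with compact boundary. Our working hypothesis is
\begin{equation}\label{iso}
r_A(\Omega)\ge(1-\delta)r_V(\Omega)\quad\text{whenever } r_V(\Omega)\ge r_0,
\end{equation}
with $\delta\le10^{-3}$. The bound $\mathfrak m(L)\le m$ is \eqref{iso} with $r_0=L$ and $\delta=m/2L$.

By approximation, \eqref{iso} extends to sets of finite volume and perimeter. All such sets satisfy $(1-\delta)r_V\le r_A+r_0$. Apply this to the superlevel sets of a $BV$ function $\varphi:M\to[0,1]$ with support of finite volume. Minkowski's inequality gives
\begin{equation}\label{sob}
(1-\delta)\Big(\frac1\omega\int\varphi^{3/2}\Big)^{1/3}\le\Big(\frac1{4\pi}\int|D\varphi|\Big)^{1/2}+r_0 .
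\end{equation}
For Lipschitz $\varphi$ with compact support, applying \eqref{sob} to $[\varphi]^4$ and using Cauchy--Schwarz gives
\begin{equation}\label{cap}
\Vol\{\varphi\ge1\}\le C\Big(r_0+\int|\nabla\varphi|^2\Big)^3 .
\end{equation}

\begin{lem}\label{finite mass}
Suppose $m>\max(\miso(M),0)$. Then $M$ has infinite volume, and there is $r_0\ge m$ such that $r_V\le r_A+m/2$ whenever $r_V\ge r_0$. In particular $\mathfrak m(L)\le m$ for $L\ge r_0$, and \eqref{sob} holds with $\delta=0$.
\end{lem}
\begin{proof}
Fix $m'$ with $\max(\miso,0)<m'<m$. There is a compact smooth domain $K$ such that all $\Omega\supset K$ satisfy
$$r_V^3\le r_A^3+\tfrac32m'r_A^2\le(r_A+m'/2)^3.$$
If $M$ had finite volume, the coarea formula would give $\Omega\supset K$ with $r_A$ arbitrarily small, contradicting the first inequality. For general $\Omega$, apply the inequality to $\Omega\cup K$ to get $r_V(\Omega)\le(r_A(\Omega)^2+r_A(K)^2)^{1/2}+m'/2$. The lemma follows.
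\end{proof}

\subsection{Charts}
\begin{defn}
A \emph{chart of radius $\Lambda\in(0,\infty]$ and mass $\mu$} on a complete $3$-manifold $M$ consists of an open set $U$ in the interior, a $C^2$ map $\uu:U\to\BB(\Lambda)$, and a locally Lipschitz function $F:U\to[0,1)$, such that:
\begin{enumerate}
\item[(C1)] $|d\uu\,d\uu^T-\Id|\le F/2$;
\item[(C2)] $\{F\le\tau\}\cap\uu^{-1}(A)$ is closed in $M$ whenever $\tau<1$ and $A\subset\BB(\Lambda)$ is closed in $\R^3$;
\item[(C3)] $\int_U|\nabla F|^2\le\mu$, and $\Vol\{F\ge\eps\}\le(\mu/\eps^2)^3$ for all $\eps>0$;
\item[(C4)] $\int_{\BB(\Lambda)}|\#\uu^{-1}(y)-1|\,dy\le\mu^3$.
\end{enumerate}
\end{defn}

Let $\uu$ be any $C^2$ map with $|d\uu\,d\uu^T-\Id|\le\frac12$ on an open set, and let $\varphi\ge0$ have compact support in that set. Following \cite{DS25}, apply the Euclidean Sobolev inequality to $y\mapsto\sum_{\uu(x)=y}\varphi(x)$. This gives the first of the inequalities
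\begin{equation}\label{chart sob}
\|\varphi\|_{L^{3/2}}\le C\|\nabla\varphi\|_{L^1},\qquad\|\varphi\|_{L^6}\le C\|\nabla\varphi\|_{L^2}.
\end{equation}
The second is the first applied to $\varphi^4$. Both extend to bounded $\varphi$ whose support is closed in $M$ and has finite volume.

\begin{lem}\label{degree}
If (C1)--(C3) hold and $\#\uu^{-1}$ is locally integrable on $\R^3$, then $\int_{\BB(\Lambda)}|\#\uu^{-1}-k|\le C\mu^3$ for some integer $k$.
\end{lem}
\begin{proof}
By (C3) and the coarea formula, $\mathcal H^2\{F=\tau\}\le C\mu^2$ for some $\tau\in(\frac14,\frac12)$. Let $n(y)$ count the preimages of $y$ in $\{F\le\tau\}$. By (C2) and the divergence theorem, $n$ has total variation at most $C\mu^2$ in $\BB(\Lambda)$. The Sobolev--Poincar\'e inequality gives an integer $k$ with $\int|n-k|\le\int|n-k|^{3/2}\le C\mu^3$. Finally, $\int(\#\uu^{-1}-n)\le C\Vol\{F>\tau\}\le C\mu^3$.
\end{proof}

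\section{Integral estimates for the Green function}\label{sec green}

In this section $M$ is an exterior manifold satisfying \eqref{iso}. By \eqref{cap}, compact sets of large volume have positive capacity. Hence $G$ exists, and it is symmetric.

Fix an interior point $p$. Put $w:=G(p,\cdot)$, $\rho=\rho_p:=1/w$, $B(t):=B_p(t)$, and
$$\mathcal T=\mathcal T_p:=\nabla^2\rho-\rho^{-1}\big(|\nabla\rho|^2g-d\rho\otimes d\rho\big).$$
Note that $|\nabla|\nabla\rho||\le|\mathcal T|$. Near $p$, the function $w-1/d$ and its gradient are bounded, and its Hessian is $O(1/d)$. In particular $\rho^2$ is $C^2$. Outside any neighborhood of $p$, $w$ is bounded. Its critical set has measure zero.

The function $w$ is an increasing limit of Dirichlet Green functions $w_j$, and $\min(w_j,s)$ has energy $4\pi s$. So \eqref{cap}, followed by an integration by parts, gives
\begin{equation}\label{flux}
\Vol\{w>s\}\le C(r_0+1/s)^3,\qquad\int_{\{w=s\}}|\nabla w|=4\pi\quad\text{for a.e. }s>0 .
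\end{equation}

\begin{prop}\label{green}
For a.e.\ $t>0$ we have $\int_{\{\rho=t\}}|\nabla\rho|^2\le4\pi t^2$. For all $t\ge r_0$,
$$\omega t^3\le\Vol B(t)\le(1+C\delta)\omega t^3,\quad\int_{B(t)}(|\nabla\rho|-1)^2\le C\delta t^3,\quad\int_{B(t)}\frac{|\mathcal T|^2}{|\nabla\rho|}\le C\delta t.$$
\end{prop}

We do not know that $w\to0$ at infinity, so the proof needs three lemmas. Fix $T$ so large that $B:=\{w\ge T\}$ is a small smooth ball. The first lemma is a variant of the formula of Stern \cite{Ste22} and Bray--Stern \cite{BS19}. For a function $v$ we write $a=|\nabla v|$ and $\nu=\nabla v/a$. Integrals involving $1/a$ are taken over $\{a>0\}$.

\begin{lem}\label{stern}
Let $\Omega$ be a compact connected smooth neighborhood of $B\cup\partial M$ with connected complement, and let $\Gamma:=\partial\Omega\setminus\partial M$. Let $v$ be smooth on $\overline{\Omega\setminus B}$, with $v=T$ on $\partial B$, $v=0$ on $\Gamma$, and $\partial_nv=0$ on $\partial M$. Suppose $\Delta v=-\theta v_{\nu\nu}$, where $0\le\theta\le1$ and $\theta\,\nu\otimes\nu$ is smooth. Then $S:=|\nabla^2v|^2-(\Delta v)^2\ge\frac23|\nabla^2v|^2$, and for smooth $\phi\ge0$,
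$$\int\phi(v)\frac S{2a}\le4\pi\int_0^T\phi-\int\phi'(v)(1+\theta)a\,v_{\nu\nu}-\int_{\partial B\cup\Gamma}\phi(v)Ha,$$
where $H$ is the outward mean curvature of $\Omega\setminus B$.
\end{lem}
\begin{proof}
By the maximum principle, $\{v>s\}\cup B$ and $\{v<s\}\cup(M\setminus\Omega)$ are connected. If a regular level set had two components, neither would separate $M$. So regular level sets are connected, and their Euler characteristic is at most $2$.

Put $Q:=|\nabla a|^2+\theta v_{\nu\nu}^2$. The tangential trace of $\nabla^2v$ is $-(1+\theta)v_{\nu\nu}$, so
$$|\nabla^2v|^2\ge|\nabla a|^2+\tfrac12(1+\theta)^2v_{\nu\nu}^2.$$
This gives $S\ge\frac23|\nabla^2v|^2$ and $S\ge Q$. For $\kappa>0$ let $a_\kappa:=(a^2+\kappa)^{1/2}$ and $X_\kappa:=(\nabla_{\nabla v}\nabla v-\Delta v\,\nabla v)/a_\kappa$. By Bochner's formula,
$$\Div X_\kappa=\frac{S+\Ric(\nabla v,\nabla v)}{a_\kappa}-\frac{a^2Q}{a_\kappa^3}\ge-|\Ric|\,a .$$
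Let $K$ be the Gauss curvature of the level sets. At regular points, the Gauss equation reads $2\Ric(\nabla v,\nabla v)=a^2(R-2K)-S+2Q$. So $\Div X_\kappa\to S/2a+(R/2-K)a$ there as $\kappa\to0$.

Integrate $\phi(v)\Div X_\kappa$ by parts and let $\kappa\to0$. Over a small neighborhood of the critical values, use the lower bound above. The resulting error tends to $0$ as the neighborhood shrinks, by Sard's theorem and the coarea formula. The limit flux is $-Ha$ on $\partial B\cup\Gamma$, and it is $-a\,\mathrm{II}(\nu,\nu)$ on $\partial M$. The boundary of a level set has geodesic curvature $H-\mathrm{II}(\nu,\nu)$. After Gauss--Bonnet, the terms on $\partial M$ therefore add up to $-\int_{\partial M}\phi(v)Ha\le0$. Since $R\ge0$, the inequality follows.
\end{proof}

The second lemma uses Gromov's $\mu$-bubbles \cite{Gro19}. It needs no curvature assumption.

\begin{lem}\label{wall}
Let $N$ be a complete connected noncompact $3$-manifold, and let $K\supset\partial N$ be compact and connected. There is a compact set $K'$ with the following property. For every $\kappa>0$ there is a compact connected smooth neighborhood $\Omega$ of $K$, with no bounded complementary component, and a smooth function $h\ge0$ on $\Gamma=\partial\Omega\setminus\partial N$, such that $H\ge-h$ on $\Gamma$ and
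$$\int_\Gamma hf^2\le2\int_{\Omega\setminus K}|\nabla f|^2+\kappa\int_{(\Omega\cap K')\setminus K}f^2\quad\text{for all }f\in H^1(\Omega\setminus K).$$
\end{lem}
\begin{proof}
Take a smooth proper function $r$, bounded below, with $|\nabla r|\le1$, $r<0$ on $K$, and $0$ a regular value. Put $K':=\{1\le r\le2\}$. Let $\beta\not\equiv0$ be smooth, with values in $[0,1]$ and support in $(1,2)$. The solution of
$$k'=k^2/2+\kappa\beta,\qquad k(1)=0,$$
blows up at some $r_1<\infty$. Decreasing $\kappa$, we may assume that $r_1$ is a regular value of $r$. Extend $k$ smoothly to $(0,1)$ with $k\le0$ and $k(0+)=-\infty$, and write $k$ also for $k\circ r$.

Minimize $\Area(\partial\Omega)+\int(1_\Omega-1_{\{r\le1\}})k$ among sets with $\{r\le0\}\Subset\Omega\Subset\{r<r_1\}$. A smooth minimizer exists because $k$ diverges with these signs at the two sides of a compact band \cite[Proposition 2.1]{Zhu21}, \cite[Proposition 12]{CL24}. It has $H=-k$.

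Put $h:=k_+$ and $\psi:=hf^2$ with $f$ smooth. Compare $\Omega$ with $\Omega\setminus\{\psi>\tau\}$ and integrate over $\tau>0$. We get $\int_\Gamma\psi+\int_\Omega h\psi\le\int_\Omega|\nabla\psi|$. Since $2h|f||\nabla f|\le\frac12h^2f^2+2|\nabla f|^2$, it follows that
$$\int_\Gamma hf^2\le\int_{\Omega\cap\{r\ge1\}}\Big(\big(|\nabla h|-\tfrac12h^2\big)f^2+2|\nabla f|^2\Big).$$
Here $|\nabla h|-\frac12h^2\le\kappa1_{K'}$. Finally, keep the component of $\Omega$ containing $K$ and fill in its bounded complementary components. The inequality is preserved.
\end{proof}

\begin{lem}\label{stern w}
Let $a=|\nabla w|$ and $N:=\{w\le T\}$. Then $\int_N(|\nabla^2w|^2/a+a^3)<\infty$. For $0\le\phi\in C_c^\infty(0,T)$,
\begin{equation}\label{convex}
\int\phi(w)\frac{|\nabla^2w|^2}{2a}\le4\pi\int\phi+\int\phi''(w)a^3 .
\end{equation}
\end{lem}
\begin{proof}
\emph{Step 1: finiteness.} Apply Lemma \ref{wall} to an exhaustion $K_j\supset B\cup\partial M$, with $\kappa_j^2\Vol(K_j')\le1$. Since $M$ has one end, each $\Omega_j$ has connected complement. Let $v_j$ be harmonic on $\Omega_j\setminus B$ with the boundary conditions of Lemma \ref{stern}, and let $a_j:=|\nabla v_j|$.

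The function $v_j$ lies between $w$ and the Dirichlet Green function of $\Omega_j$. So $v_j\to w$ smoothly on compact subsets of $N$, and $\int a_j^2=T\int_{\partial B}a_j$ is bounded. Use Lemma \ref{stern} with $\phi=1$, Lemma \ref{wall} with $f=\sqrt{a_j}$, and Kato's inequality $|\nabla a_j|^2\le\frac23|\nabla^2v_j|^2$:
$$\frac12\int\frac{|\nabla^2v_j|^2}{a_j}\le O(1)+\int_{\Gamma_j}ha_j\le O(1)+\frac13\int\frac{|\nabla^2v_j|^2}{a_j}.$$
So these integrals are bounded. Integration by parts gives
$$\int a_j^3=O(1)-\int v_j\langle\nabla a_j,\nabla v_j\rangle\le O(1)+T\Big(\int\frac{|\nabla a_j|^2}{a_j}\Big)^{1/2}\Big(\int a_j^3\Big)^{1/2},$$
so $\int a_j^3$ is bounded too. Fatou's lemma gives the first claim.

\emph{Step 2: the inequality.} Part of $\int a_j^3$ might escape to infinity, so we use a different approximation. Put $\Psi(\xi):=\frac13((1+|\xi|^2)^{3/2}-1)$, which is comparable to $|\xi|^2+|\xi|^3$, and
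$$J_\eps(v):=\int_N\Big(\tfrac12|\nabla v|^2+\eps\Psi(\nabla v)\Big).$$
By Step 1 and \eqref{flux}, the gradients of $\chi_kT(w-s)_+/(T-s)$ tend to $\nabla w$ in $L^2\cap L^3$ as $k\to\infty$ and then $s\to0$. So for a large enough domain $\Omega$ as in Lemma \ref{stern}, the minimizer $v_\eps$ with values $T$ on $\partial B$ and $0$ outside $\Omega$ satisfies $J_\eps(v_\eps)\le J_\eps(w)+\eps^2$. Since $\int_N\langle\nabla w,\nabla v_\eps\rangle=4\pi T=\int_Na^2$, this says
$$\tfrac12\int_N|\nabla(v_\eps-w)|^2+\eps\int_N\Psi(\nabla v_\eps)\le\eps\int_N\Psi(\nabla w)+\eps^2 .$$
Hence $\nabla v_\eps\to\nabla w$ in $L^2(N)$, and $\limsup\int\Psi(\nabla v_\eps)\le\int\Psi(\nabla w)$. By Scheff\'e's lemma, $\nabla v_\eps\to\nabla w$ in $L^3(N)$ as well.

With $a_\eps=|\nabla v_\eps|$, the Euler--Lagrange equation is $\Div((1+\eps\sqrt{1+a_\eps^2})\nabla v_\eps)=0$. Its solutions are smooth up to the boundary, with interior estimates uniform in $\eps$ \cite{Lie88,Lie91}. So $v_\eps\to w$ smoothly in the interior. The equation has the form required in Lemma \ref{stern}, and $\theta\to0$ pointwise.

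Apply that lemma with $\phi=\eta^2$ and $\eta\in C_c^\infty(0,T)$. The integrand containing $\phi'$ is the product of
$$\eta(v_\eps)(v_\eps)_{\nu\nu}\,a_\eps^{-1/2}\qquad\text{and}\qquad2\eta'(v_\eps)(1+\theta)a_\eps^{3/2}.$$
The second factor converges strongly in $L^2$. The first is then bounded in $L^2$, by the lemma and Cauchy--Schwarz, so it converges weakly. Using Fatou's lemma on the left side, we obtain \eqref{convex} with $-\int\phi'(w)\langle\nabla a,\nabla w\rangle$ as its last term. This term equals $\int\phi''(w)a^3$, because the field $\phi'(w)a\nabla w$ and its divergence are integrable. Every admissible $\phi$ is a limit of squares in $C_c^\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{green}]
Let $E(s):=\int_{\{w=s\}}a^2$. Under $w$, the measures $a^3\dvol$ and $a\,w_{\nu\nu}\dvol$ push forward to $E\,ds$ and $E'\,ds$. Since $T$ can be arbitrarily large, \eqref{convex} bounds the pushforward of $a^{-1}|\nabla^2w|^2\dvol$ by $2E''+8\pi$ on $(0,\infty)$. Direct computation gives
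$$\frac{|\mathcal T|^2}{|\nabla\rho|}=\frac1{w^2}\Big(\frac{|\nabla^2w|^2}a-\frac{6a\,w_{\nu\nu}}w+\frac{6a^3}{w^2}\Big).$$
So, as distributions,
$$w_*\Big(\frac{|\mathcal T|^2}{|\nabla\rho|}\dvol\Big)\le-16\pi\mathcal M',\qquad\text{where}\quad16\pi\mathcal M:=\frac{8\pi}s+\frac{2E}{s^3}-\frac{2E'}{s^2}.$$
The expansion at the pole gives $E=O(s^2)$ and $E'=O(s)$ as $s\to\infty$. Thus $\mathcal M$ is nonincreasing with limit $0$, and for a.e.\ $t$,
\begin{equation}\label{AMO}
\int_{B(t)}\frac{|\mathcal T|^2}{|\nabla\rho|}\le16\pi\mathcal M(1/t).
\end{equation}

The function $y(s):=s-E(s)/(4\pi s)$ satisfies $y'=2s\mathcal M\ge0$. We claim that $y(0+)=0$. Otherwise $E(s)/s$ is bounded below by a positive constant near $0$, and so $\int_{\{w<T/2\}}a^3/w^2=\infty$.

On the other hand, Hardy's inequality $\int f^2a^2/w^2\le4\int|\nabla f|^2$ holds for $f$ with compact support away from $p$. One sees this by testing $\Delta w=0$ with $f^2/w$. By truncation and the cutoffs $\chi_k$, it extends to $f\in L^4$ of finite energy vanishing near $p$. By Lemma \ref{stern w} we may take $f=\sqrt a$, cut off near $B$. This proves the claim.

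Hence $y(s)\ge s^2\mathcal M(s)$. With $t=1/s$, this reads
$$b(t):=\frac1{4\pi t^2}\int_{\{\rho=t\}}|\nabla\rho|^2=\frac{E(s)}{4\pi s^2}\le1-\frac{\mathcal M(1/t)}t\le1 .$$
Let $V(t)=\omega r(t)^3:=\Vol B(t)$. By \eqref{flux}, $\int_{\{\rho=t\}}|\nabla\rho|=4\pi t^2$. H\"older's inequality then gives
\begin{equation}\label{V'}
V'\ge4\pi t^2b^{-2}\ge4\pi t^2+8\pi t\,\mathcal M(1/t),\qquad\Area\{\rho=t\}^2\le4\pi t^2V'.
\end{equation}
In particular $r(t)\ge t$. For $t\ge r_0$, the second inequality and \eqref{iso} give $r'/r^2\ge(1-\delta)^4/t^2$. Integrating from $t$ to $\infty$ yields $r(t)\le(1-\delta)^{-4}t$, which is the volume bound.

Integrating the first inequality in \eqref{V'} over $[t,2t]$ now gives $\mathcal M(1/t)\le C\delta t$. With \eqref{AMO}, this bounds $\mathcal T$. Finally, $\int_{B(t)}|\nabla\rho|^2=\omega t^3$ and $\int_{B(t)}|\nabla\rho|^3\le\omega t^3$, so
$$\int_{B(t)}(|\nabla\rho|-1)^2(1+2|\nabla\rho|)=\int_{B(t)}\big(1-3|\nabla\rho|^2+2|\nabla\rho|^3\big)\le V(t)-\omega t^3\le C\delta t^3.\qedhere$$
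\end{proof}

\section{Almost Euclidean charts}\label{sec charts}

We keep the assumptions of Section \ref{sec green}. The first lemma, in the spirit of Alt--Caffarelli--Friedman \cite{ACF84}, replaces a Poincar\'e inequality. For $\psi:M\to[0,1]$, define $r_\psi(t)$ by $\omega r_\psi(t)^3=\int_{B_p(t)}\psi^6$.

\begin{lem}\label{ACF}
Let $\psi,\tilde\psi:M\to[0,1]$ be locally Lipschitz, with energy at most $e$ on $B_p(T)$. Let $t<T$, and let $r_1:=C(r_0+e)$ with $C$ large.
\begin{enumerate}
\item If $\psi\tilde\psi=0$ and $r_\psi(t),r_{\tilde\psi}(t)\ge r_1$, then $(r_\psi r_{\tilde\psi})(T)\ge(T/t)^{5/2}(r_\psi r_{\tilde\psi})(t)$.
\item If \eqref{sob} holds with $\delta=0$ and $r_\psi(t)\ge r_1$, then $r_\psi(T)/T\ge r_\psi(t)/(2t)$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $r=r_\psi(\tau)$ and $\alpha(\tau):=(4\pi\tau^2)^{-1}\int_{\{\rho=\tau,\,\psi>0\}}|\nabla\rho|^2$. For a.e.\ $\tau<T$, H\"older's inequality bounds the total variation of $\psi^41_{B_p(\tau)}$ by
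$$4(e\omega r^3)^{1/2}+(4\pi r^2r')^{2/3}(4\pi\tau^2\alpha)^{1/3}.$$
So \eqref{sob} gives, for a.e.\ $\tau\in(t,T)$,
$$\alpha^{1/2}\,\tau r'/r\ge\big(1-\delta-10^{-3}(r_1/r)^{1/4}\big)^3 .$$
In case (1), Proposition \ref{green} gives $\alpha+\tilde\alpha\le1$, so $\alpha^{-1/2}+\tilde\alpha^{-1/2}\ge2\sqrt2$. Hence $\tau(\log r_\psi r_{\tilde\psi})'\ge5/2$. In case (2), $\alpha\le1$ gives $(1+10^{-2}(r_1/r)^{1/4})r'/r\ge1/\tau$. Both claims follow by integration.
\end{proof}

Put $Y_p:=\nabla(\rho_p^2/2)$. Then
\begin{equation}\label{Y}
|Y_p|=\rho_p|\nabla\rho_p|,\qquad\nabla Y_p=|\nabla\rho_p|^2\Id+\rho_p\mathcal T_p .
\end{equation}

\begin{prop}\label{poles}
Let $\eta>0$, and let $K$ be sufficiently large depending only on $\eta$. Suppose \eqref{iso} holds with $r_0\le1/K$ and $0<\delta\le K^{-4}$. Then for every interior point $o=p_0$ there are points $p_1,p_2,p_3$, a vector $\mathbf c\in\R^3$, and a matrix $A$ with $|A|,|A^{-1}|\le K$, with the following property. Put $v^j:=(\rho_o^2-\rho_{p_j}^2)/2$, $\uu:=A(v^1,v^2,v^3)+\mathbf c$, and
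$$F:=100\Big(|d\uu\,d\uu^T-\Id|+|\uu-d\uu(Y_o)|+\sum_{j=0}^3\big||\nabla\rho_{p_j}|-1\big|\Big).$$
Then
$$\int_{B_o(10)\cap\{F<4\}}|\nabla F|^2\le K\delta,\qquad\Vol\big(B_o(10)\cap\{F>K\sqrt\delta\}\big)\le\eta .$$
\end{prop}
\begin{proof}
Suppose this fails for $(M_i,o_i)$ and $K_i\to\infty$. All limits are taken along a fixed nonprincipal ultrafilter, and we omit the index $i$. A \emph{pole} $p$ is a sequence of interior points. Convergence \emph{in $p$-measure} means convergence in measure on $B_p(t)$ for every fixed $t$.

\emph{Step 1: functions of small energy are almost constant.} Let $Q$ and $\zeta$ be locally Lipschitz, with $0\le\zeta\le1$ and $\zeta\to1$ in $p$-measure. Suppose that
$$\int_{B_p(t)\cap\{\zeta>0\}}\big(|\nabla\zeta|^2+|\nabla Q|^2\big)\to0\quad\text{for every }t.$$
Let $\bar Q$ be a median of $Q$ on $B_p(1)$. We claim that $Q-\bar Q\to0$ in $p$-measure.

For $\tau>0$ put $\psi:=\zeta[(Q-\bar Q)/\tau-1]$ and $\tilde\psi:=\zeta[1-(Q-\bar Q)/\tau]$. Then $\psi\tilde\psi=0$ and $\lim r_{\tilde\psi}(1)>0$. Suppose that $\lim r_\psi(t)>0$ for some $t$. By Lemma \ref{ACF}(1), $\lim(r_\psi r_{\tilde\psi})(T)$ grows at least like $T^{5/2}$. But it is at most $T^2$ by Proposition \ref{green}. So $\Vol(B_p(t)\cap\{Q\ge\bar Q+2\tau\})\to0$. The same argument applies to $-Q$.

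\emph{Step 2: a distance between poles.} Call a pole $p$ \emph{near} if
$$\lim\Vol(B_p(t_0)\cap B_o(t_0))>0\quad\text{for some }t_0.$$
Let $\beta$ be a cutoff equal to $1$ on $[\frac12,2]$ and supported in $(\frac14,4)$. For near $p$ put
$$\zeta_p:=\beta(|\nabla\rho_o|)\,\beta(|\nabla\rho_p|)\,\big[2-|Y_p-Y_o|/(4t_0)\big].$$
On $\{\zeta_p>0\}$ we have $\rho_p\le16\rho_o+32t_0$ and $\rho_o\le16\rho_p+32t_0$. So by Proposition \ref{green} and \eqref{Y}, $\zeta_p$ has energy $O(\delta)$ on each $B_o(t)$ and on each $B_p(t)$. Moreover $\zeta_p=1$ on $B_p(t_0)\cap B_o(t_0)$, outside a set whose volume tends to $0$.

By Step 1 with $Q=\zeta_p$ and $\zeta=1$, we get $\zeta_p\to1$ both in $o$-measure and in $p$-measure. By the comparison of $\rho_p$ with $\rho_o$, these two notions of convergence coincide. We call both simply convergence in measure.

Let $p,q$ be near. By Step 1 with $\zeta=\zeta_p\zeta_q$, the function $\langle Y_o-Y_p,Y_o-Y_q\rangle$ converges in measure to a finite constant $\langle p,q\rangle$. This kernel is positive semidefinite. Also $|Y_p-Y_q|$ converges in measure to the associated distance $d(p,q)$.

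\emph{Step 3: the kernel has rank at least $3$.} Suppose not. Then there is a map $P$ from the near poles to $\R^2\subset\R^3$ with $P(o)=0$ and $|P(p)-P(q)|=d(p,q)$. For near $q$ and fixed $\kappa>0$, put
$$\Phi_{q,\kappa}(x):=\frac1{\Vol B_q(\kappa)}\int_{B_q(\kappa)}\min\big(G(x,y),1/\kappa\big)\dvol(y).$$
This function is continuous, has finite energy, and is superharmonic with respect to the Neumann condition. By \eqref{Y} and Step 2, for near $p$ we have $(|\rho_p-d(p,q)|-\kappa)_+\to0$ in measure on $B_q(\kappa)$. Hence
\begin{equation}\label{Phi}
\frac1{d(p,q)+\kappa}\le\lim\Phi_{q,\kappa}(p)\le\frac1{(d(p,q)-\kappa)_+}.
\end{equation}
If $p$ is not near, then $\lim\Phi_{o,\kappa}(p)=0$.

A circle in $\R^3$ has zero Newtonian capacity. So we can fix $\kappa<\frac1{10}$ such that every probability measure on the planar annulus $\{1-\kappa\le|y|\le1+\kappa\}$ has Newtonian energy greater than $4$.

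Let $O:=\{\Phi_{o,\kappa}>1\}$. It contains $o$. If $x\in O$, then $x\in B_y(2)$ for a fraction at least $\kappa/2$ of the points $y\in B_o(\kappa)$. So $O$ has finite volume by Fubini's theorem, and in particular $\partial O\ne\emptyset$. Let $\Gamma$ be the closure of $\{P(p):\lim\Phi_{o,\kappa}(p)=1\}$. By \eqref{Phi}, it is a nonempty compact subset of the annulus.

There are $y_1,\dots,y_n\in\Gamma$ with $\frac1n\sum_j|y-y_j|^{-1}>4$ for all $y\in\Gamma$. This is the classical comparison of capacity with the Chebyshev constant. If it failed, we could choose $y_{n+1}\in\Gamma$ inductively with $\sum_{j\le n}|y_{n+1}-y_j|^{-1}\le4n$, and a weak limit of the empirical measures would have energy at most $4$.

By compactness, there is $\kappa'<\kappa$ such that $\frac1n\sum_j(|y-y_j|+2\kappa')^{-1}>4$ on $\Gamma$. Choose near poles $q_j$ with $|P(q_j)-y_j|<\kappa'$, and put $\Phi:=\frac1n\sum_j\Phi_{q_j,\kappa'}$. By \eqref{Phi}, $\lim\Phi(p)>4$ for every pole $p$ with $\lim\Phi_{o,\kappa}(p)=1$.

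It follows that $\Phi>3$ on $\partial O$ for almost all $i$. Otherwise the violating points, moved slightly into the interior if necessary, would form such a pole. Then $(3-\Phi)_+1_O$ is a bounded subharmonic function that vanishes outside a set of finite volume. Testing with the cutoffs $\chi_k$ shows that it is constant, hence zero. So $\Phi(o)\ge3$. But \eqref{Phi} gives $\lim\Phi(o)\le(1-3\kappa)^{-1}<3$, a contradiction.

\emph{Step 4: conclusion.} Choose near poles $p_1,p_2,p_3$ such that $(\langle p_j,p_k\rangle)$ is positive definite. Put $\zeta:=\zeta_{p_1}\zeta_{p_2}\zeta_{p_3}$. By \eqref{Y} and Proposition \ref{green}, the functions $\langle\nabla v^j,\nabla v^k\rangle$ and $v^j-dv^j(Y_o)$ have energy $O(\delta)$ on $B_o(t)\cap\{\zeta>0\}$. So Step 1 applies to them after division by $K\sqrt\delta$.

Let $A$ be the inverse square root of the matrix of medians of $\langle\nabla v^j,\nabla v^k\rangle$. Let $-A^{-1}\mathbf c$ be the vector of medians of $v^j-dv^j(Y_o)$. Then $A$ has an invertible limit, and $F/(K\sqrt\delta)\to0$ in measure.

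On $B_o(10)\cap\{F<4\}$,each $|\nabla\rho_{p_j}|$ lies in $[\frac12,2]$ and each $|\nabla v^j|$ is bounded. So each $\rho_{p_j}$ is bounded there, and $F$ has energy $O(\delta)$ on this set. Since $K\to\infty$, the conclusion holds for almost all $i$, a contradiction.
\end{proof}

\begin{prop}\label{charts}
Let $M$ be an exterior manifold, $o$ an interior point, and $m>0$.
\begin{enumerate}
\item If $\mathfrak m(L)\le m\le L/C$, then $M$ has a chart of radius $2L$ and mass $Cm$ on which $\big||\uu|-\rho_o\big|\le CLF$.
\item If $\miso(M)<m$, then $M$ has a chart of infinite radius and mass $Cm$ with $\Vol(M\setminus U)<\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Fix a small universal $\eta$, and then a large universal $K$. Rescale so that $L=1/K$, and apply Proposition \ref{poles} with $\delta=m/2L$.

On $\partial M$ the differential $d\uu$ kills the normal, so $F\ge100$ there. On $B_o(10)\cap\{F<4\}$, \eqref{Y} gives $\big||\uu|-\rho_o\big|\le F/3$. Therefore
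$$U:=B_o(3)\cap\{F<1\}\cap\{|\uu|<2\}$$
satisfies (C1) and (C2) with $\Lambda=2$.

For $4K\sqrt\delta\le\eps\le1$, put $e:=K\delta/\eps^2$ and
$$V_k:=\Vol\{\rho_o<5+2^{-k},\ (2-2^{-k})\eps/4<F<2+2^{-k}\}.$$
Apply \eqref{chart sob} to a product of cutoffs in $\rho_o$ and in $F$. This gives $V_{k+1}\le C64^k(e+V_k)^3$, and we have $V_0\le\eta$. If $V_k\ge e$ for all $k$, the recursion forces $V_k\to0$ when $\eta$ is small, which is absurd. Hence
$$\Vol\{\rho_o\le5,\ \eps/2\le F\le2\}\le e.$$
One more application of \eqref{chart sob} gives $\Vol(U\cap\{F\ge\eps\})\le Ce^3$. So (C3) holds with $\mu=CK^2\delta$. For $\eps<4K\sqrt\delta$ it is trivial, because $\Vol(U)\le C$.

Up to volume $\eta$, the set $U$ lies between $B_o(2-1/K)$ and $B_o(2+1/K)$. The Jacobian determinant of $\uu$ on $U$ is within $2\%$ of $1$ in absolute value. So the mean of $\#\uu^{-1}$ over $\BB(2)$ lies in $(0.9,1.1)$. Since $\mu\le CK^{-2}$ is small, the integer in Lemma \ref{degree} is $1$. This gives (C4). Scaling back, we have a chart of radius $2KL$ and mass $Cm$, which we restrict to $\uu^{-1}(\BB(2L))$.

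(2) By Lemma \ref{finite mass}, the construction applies along a sequence $L_k\to\infty$. Put $S_k:=KL_k$. Let $(U_k,\uu_k,F_k)$ be the resulting charts of radius $2S_k$. Here $\uu_k$ and $F_k$ are defined on all of $M$, and up to an additive constant
$$\uu_k=A_k\big((\rho_o^2-\rho_{p_j}^2)/2S_k\big)_{j=1}^3,\qquad p_j=p_j(k).$$

The function $\psi=[2F_k]$ has energy at most $Cm$ on $B_o(S_k)$, and $r_\psi(S_k)<S_k/4$ if $\eta$ is small and $K$ is large. By Lemma \ref{ACF}(2), there is $t_0$, independent of $k$, such that
\begin{equation}\label{anchor}
\Vol\big(B_o(t)\cap\{F_k<\tfrac12\}\big)\ge\omega t^3/2\quad\text{for }t_0\le t\le S_k .
\end{equation}
So $\{F_k<\frac12\}$ meets a fixed compact set in a definite volume. On that intersection, $|\nabla\rho_{p_j}|\le2$, and $\rho_{p_j}/S_k$ is bounded above and below by positive constants. Hence $p_j\to\infty$. By Harnack's inequality on the fixed manifold $M$, the ratio $\rho_{p_j}/S_k$ is bounded above and below on every compact set.

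Proposition \ref{green} and the local Poincar\'e inequality now bound $|\nabla\rho_{p_j}|^{1/2}$ in $H^1_{\mathrm{loc}}$. So the harmonic functions $S_k^2/\rho_{p_j}$ have gradients bounded in $L^1_{\mathrm{loc}}$, and hence in $C^\infty_{\mathrm{loc}}$. Along a subsequence, $\uu_k-\uu_k(o)\to\uu$ in $C^2_{\mathrm{loc}}$, and $F_k\to F$ locally uniformly with local Lipschitz bounds.

Let $U:=\{F<1\}$. Each compact subset of $U$ lies in $U_k$ for large $k$. Then (C1) and (C2) are clear, and (C3) follows by lower semicontinuity. Preimages in $U$ persist under $C^1$-small perturbations of $\uu$, so Fatou's lemma gives $\int(\#\uu^{-1}-1)_+\le Cm^3$. By \eqref{anchor}, $U$ has infinite volume. So the integer in Lemma \ref{degree} is $1$, and (C4) holds.

Finally, $[4F-2]$ and $[2-4F]$ have finite energy and product zero. The second equals $1$ on a set of infinite volume. By Lemma \ref{ACF}(1) and the cubic growth of Green balls, the first lies in $L^6$. Thus $\Vol(M\setminus U)<\infty$.
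\end{proof}

\section{Excision and measured Gromov--Hausdorff convergence}\label{sec GH}

This section uses no curvature assumption. Fix a chart $(U,\uu,F)$ of radius $2\Lambda$ and mass $m$, where $Cm\le\Lambda\le\infty$ with $C$ large. Put $D:=\overline\BB(\Lambda)$ and $N:=\uu^{-1}(D)$. Boundaries of subsets of $N$ are taken relative to $N$.

\begin{prop}\label{excision}
There is a connected domain $W\subset N$, closed in $M$ and with smooth boundary, such that $\Area(\partial W)\le Cm^2$, $\Vol(N\setminus W)\le Cm^3$, and $\uu|_W$ satisfies (3) and (4) of Theorem \ref{main} with $L=\Lambda$.
\end{prop}

The first lemma will bound distances from above, and the second from below.

\begin{lem}\label{segments}
Let $0<\eps\le\frac14$ and $\ell\ge m$. Let $E\subset N\cap\{F\le\eps\}$ be closed, with $\mathcal H^2(\partial E)\le\ell^2$ and $\Vol(N\setminus E)\le\ell^3$. Then there is a Borel set $\mathcal C\subset E$ with
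$$\Vol(N\setminus\mathcal C)+|D\setminus\uu(\mathcal C)|\le C(\ell/\eps)^3,$$
such that any $x,x'\in\mathcal C$ are joined in $E$ by a path of length at most $(1+C\eps)|\uu(x)-\uu(x')|$.
\end{lem}
\begin{proof}
Put $I(y):=\int_{\partial E}|y-\uu(z)|^{-2}d\mathcal H^2(z)$. For every measurable $A\subset\R^3$ we have $\int_AI\le C\ell^2|A|^{1/3}$. Hence $|\{I>c\eps^2\}|\le C(\ell/\eps)^3$, where $c$ is a small constant fixed below.

Let $\mathcal G$ be the set of $y\in D\setminus\uu(\partial E\cup(N\setminus E))$ with $\#\uu^{-1}(y)=1$ and $I(y)\le c\eps^2$. Put $\mathcal C:=\uu^{-1}(\mathcal G)$. The volume bounds follow from (C1) and (C4).

Let $y,y'\in\mathcal G$ and $d:=|y-y'|$. The rays from $y$ that meet $\uu(\partial E)$ have solid angle at most $CI(y)$. Consider the points $z\in D$ within distance $\eps d$ of the midpoint of $[yy']$. They fill a definite fraction of a ball of radius $\eps d$. Those for which $[yz]\cup[zy']$ meets $\uu(\partial E)$ have measure at most $Cc\eps^3d^3$. So for small $c$, some such broken segment avoids $\uu(\partial E)$.

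Lift this segment, starting at the preimage of $y$. The lift cannot cross $\partial E$, and it exists up to the endpoint because $E$ is complete. It ends at the unique preimage of $y'$, and (C1) bounds its length.
\end{proof}

\begin{lem}\label{cut}
There is a locally Lipschitz function $h:N\to[0,1]$, equal to $1$ on $\{F\ge\frac14\}$, with $\int|\nabla h|\le Cm^2$ and $\Vol\{h>0\}\le Cm^3$, and with the following property. For each dyadic $\eps\le\frac1{16}$ there is a finite union of balls $H_\eps\subset\R^3$, with sum of diameters at most $Cm\eps^{-12}$, such that $F<2\eps$ on $\{h<1\}\setminus\uu^{-1}(H_\eps)$.
\end{lem}
\begin{proof}
Put $\varphi_\eps:=[F/\eps-1]$ and $\ell:=m/\eps^2$. By (C3), the measure
$$\lambda:=1_{\{F\ge\eps/2\}}\big(\eps^{-2}|\nabla F|^2+\ell^{-2}\big)\dvol$$
has mass at most $C\ell$. Tile $\R^3$ by cubes of side $\ell$. For each cube $Q$ meeting $D$, put $\lambda_Q:=\lambda(\uu^{-1}(3Q))$. Call $Q$ \emph{heavy} if $\lambda_Q>\eps m^2/\ell$ or if $Q$ meets $\BB(10\ell)$, and \emph{light} otherwise. There are at most $C\eps^{-5}$ heavy cubes.

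If $Q$ is light, then $3Q\Subset\BB(2\Lambda)$. Apply \eqref{chart sob} to a product of cutoffs in $F$ and in $\uu$, and then use Cauchy--Schwarz:
$$\Vol\big(\uu^{-1}(Q)\cap\{\eps\le F\le\tfrac14\}\big)\le C\lambda_Q^3,\qquad\int_{\uu^{-1}(Q)}|\nabla\varphi_\eps|\le C\lambda_Q^2 .$$
Summed over the light cubes, these are at most $C\eps m^3$ and $C\eps m^2$.

Let $s:=m\eps^{-7}$, and let $\beta_\eps:=[\operatorname{dist}(\cdot,\text{heavy cubes})/s]$. The set $\{\beta_\eps<1\}$ is covered by $C\eps^{-5}$ balls of radius $Cs$. These balls form $H_\eps$. Moreover,
$$\int_{N\cap\{F\le1/4\}}|\nabla(\beta_\eps(\uu)\varphi_\eps)|\le C\eps m^2+C\ell^3/s\le C\eps m^2 .$$
Define $h:=\max\big(\varphi_{1/8},\sup_\eps\beta_\eps(\uu)\varphi_\eps\big)$. The supremum is locally finite, because $\beta_\eps=0$ on $D\cap\BB(10\ell)$. The term $\varphi_{1/8}$ is controlled by (C3), and the other estimates are summable over dyadic $\eps$.
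\end{proof}

\begin{proof}[Proof of Proposition \ref{excision}]
\emph{Construction.} Smooth $h$ with uniform error at most $\frac1{10}$, and use the coarea formula to choose a regular level in $(\frac13,\frac23)$. We obtain a closed smooth domain $E$ with $\{h=0\}\subset E\subset\{h<1\}$ and $\Area(\partial E)\le Cm^2$. Here and below, the level is chosen transverse to all boundaries already present.

Apply Lemma \ref{segments} to $E$ with $\eps=\frac14$. Then $\Vol(N\setminus\mathcal C)\le Cm^3$, and $\uu(\mathcal C)$ is $C_1m$-dense in $D$ for a universal $C_1$. Choose $\sigma=Cm$ so that any two points of $\mathcal C$ whose images are within $3C_1m$ are joined in $E$ by a path of length at most $\sigma$.

Let $f$ be the distance to $\mathcal C$ in the length metric of $E$, truncated at $3\sigma$. Then $\int_E|\nabla f|\le Cm^3$. Smooth $f$, apply the coarea formula, and round the corners. This gives a closed smooth domain $W_1$ with
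$$\{f\le\sigma\}\subset W_1\subset\{f<2\sigma\},\qquad\Area(\partial W_1)\le Cm^2 .$$

As in \cite{DS25}, we now add tubes. Take a locally finite $\sigma$-net of $W_1$ for its own length metric. Join each net point to $\mathcal C$ by an arc in $E\setminus\partial E$ of length less than $2\sigma$. By completeness, these arcs form a locally finite family. In general position, their parts outside $W_1$ are disjoint, embedded and transverse to $\partial W_1$. Thicken these parts to handles of total boundary area at most $m^2$, and round the corners. Call the result $W$.

We have $W\subset E$, and the bounds on $\Area(\partial W)$ and $\Vol(N\setminus W)$ hold. Every point of $W$ is within $\hat d$-distance $4\sigma$ of $\mathcal C$. The short paths between points of $\mathcal C$ lie in $\{f\le\sigma\}\subset W$. Chaining them along a segment of $D$ gives
\begin{equation}\label{rough}
\hat d(x,x')\le C\big(|\uu(x)-\uu(x')|+m\big)\quad\text{for all }x,x'\in W .
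\end{equation}
In particular $W$ is connected. It now suffices to prove (3) and (4) for dyadic $\eps\le\frac1{16}$, with $C\eps$ in place of the factor $\eps$.

\emph{Upper bound in (3).} By (C3), $\mathcal H^2\{F=\tau\}\le Cm^2\eps^{-4}$ for some $\tau\in(\eps/2,\eps)$. Apply Lemma \ref{segments} to $W\cap\{F\le\tau\}$ with $\ell=Cm\eps^{-2}$, and call the resulting set $\mathcal C_\eps$.

If $\Lambda\le Cm\eps^{-3}$, the bound follows from \eqref{rough}. Otherwise $\uu(\mathcal C_\eps)$ is $Cm\eps^{-3}$-dense in $D$. By \eqref{rough}, $\mathcal C_\eps$ is then $Cm\eps^{-3}$-dense in $(W,\hat d)$. Hence
$$\hat d(x,x')\le(1+C\eps)|\uu(x)-\uu(x')|+Cm\eps^{-3}.$$

\emph{Lower bound in (3).} Let $\gamma\subset W$ join $x$ to $x'$. Project $\uu\circ\gamma$ orthogonally to the line through $\uu(x)$ and $\uu(x')$. The part in $H_\eps$ covers length at most $Cm\eps^{-12}$. On the rest of $\gamma$ we have $F<2\eps$. Thus
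$$|\uu(x)-\uu(x')|\le(1+\eps)\operatorname{Length}(\gamma)+Cm\eps^{-12}.$$

\emph{Proof of (4).} The sets $W$, $N$ and $N\cap\{F<\eps\}$ differ by volume at most $Cm^3\eps^{-6}$. On the last one, the Jacobian of $\uu$ is $1+O(\eps)$. The area formula and (C4) give (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{charts}(1) and \ref{excision} give $W$ and (2)--(4). A point of $W\setminus B_p(L)$ has either $F\ge\eps$ or $|\uu|\ge(1-C\eps)L$. So by (C3) and (4),
$$\Vol(W\setminus B_p(L))\le C(\eps L^3+m^3\eps^{-6}).$$
By (4) and Proposition \ref{green}, $\Vol B_p(L)-\Vol W$ is at most the same quantity plus $CmL^2$. Taking $\eps=(m/L)^{3/7}$ proves (1).
\end{proof}

\begin{rmk}\label{AF}
On an asymptotically flat exterior region of mass $m>0$, we may instead use the harmonic coordinates of \cite{BKKS22}, with $F=2|d\uu\,d\uu^T-\Id|$ and $U=\{F<1\}$. They satisfy $\int|\nabla^2u^j|^2/|\nabla u^j|\le16\pi m$. By \eqref{chart sob} and Lemma \ref{degree}, they form a chart of infinite radius and mass $Cm$.

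Here $F=o(|x|^{-1/2})$, so only finitely many terms in the definition of $h$ are nonzero. Then $h$ has compact support, $\partial E$ is compact, and $\mathcal C\subset W$ contains a neighborhood of infinity. In particular $\partial W$ is compact, as in \cite{DS25}.
\end{rmk}

\section{An application to general ends}\label{sec ends}

We use the following theorem of Gromov and Lawson \cite[Theorem 8.8]{GL83}. In an oriented $3$-manifold with $R>0$, a complete connected oriented stable minimal surface of finite area is a sphere.

\begin{proof}[Proof of Theorem \ref{global}]
We modify $M$ into an exterior manifold, and then check that $W$ avoids the modified part. Let $\mathscr E_t$ be the $t$-neighborhood of $\mathscr E$. Put $t_1:=C_0(m+\Area(\partial\mathscr E)^{1/2})$, with $C_0$ a large universal constant.

\emph{Step 1: making $R$ positive.} Apply Lemma \ref{finite mass} and \eqref{cap} in $\overline{\mathscr E}$. As in \eqref{flux}, $M$ has a minimal Green function $G$, and for a fixed point $o$ we have $\Vol(\mathscr E\cap\{G(o,\cdot)>s\})=O(s^{-3})$ as $s\to0$.

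Sum the potentials of a compactly supported partition of unity, with small positive coefficients. This gives a smooth function $v$ of finite energy with $\Delta v<0$ and $0<v\le\min(1,G(o,\cdot))$. For $\Omega\subset\mathscr E$ we have $\int_\Omega v=O(\Vol(\Omega)^{2/3})$.

The metric $\tilde g:=(1+\tau v)^4g$ has $R>0$. It does not decrease areas, and it increases the volume of a large $\Omega\subset\mathscr E$ by $O(\tau\Area(\partial\Omega))$. So $\miso(\overline{\mathscr E},\tilde g)<2m$ for small $\tau>0$. By Lemma \ref{finite mass}, areas diverge along exhaustions, so this bound is unaffected by changes to a compact part.

\emph{Step 2: removing the other ends.} Suppose $M\setminus\mathscr E$ is noncompact; otherwise skip this step and put $(M',\hat g):=(M,\tilde g)$. Apply Lemma \ref{wall} to $(M\setminus\mathscr E,\tilde g)$, with $K$ a smooth domain containing $\mathscr E_{t_1+3}\setminus\mathscr E$. Fix $0\le\beta\in C_c^\infty$ with $\beta=1$ on $K'$. The lemma gives
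$$\mathcal Q(f):=\int_\Omega\big(8|\nabla f|^2+4\kappa\beta f^2\big)-2\int_\Gamma hf^2\ge4\int_\Omega|\nabla f|^2 .$$
Let $f$ minimize $\mathcal Q$ subject to $f=1$ on $\partial\mathscr E$. It is smooth and positive, with $2\Delta f=\kappa\beta f$ in $\Omega$ and $4\partial_nf=hf$ on $\Gamma$. So $f^4\tilde g$ has scalar curvature $f^{-4}(R-4\kappa\beta)$, which is positive for small $\kappa$. Its mean curvature on $\Gamma$ is $f^{-2}(H+h)\ge0$.

Since $\mathcal Q(f)\le\mathcal Q(1)\le4\kappa\int\beta$, we have $f\to1$ smoothly in the interior of $K$ as $\kappa\to0$. We can therefore interpolate between $1$ and $f$ in $\mathscr E_{t_1+2}\setminus\mathscr E_{t_1+1}$ while keeping $R>0$. The result is a one-ended manifold $(M',\hat g)$ with $R>0$, $b_1<\infty$ and compact mean-convex boundary, on which $\hat g=\tilde g$ in $\mathscr E_{t_1+1}$.

\emph{Step 3: removing the topology.} If $M'$ contains a closed two-sided nonseparating surface $S$, let $\gamma$ be a loop crossing it once. Otherwise, if some boundary component $S$ is not a sphere, let $\gamma$ be a proper ray from $S$ through the interior.

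Exhaust $M'$ by compact domains. Enlarge the metric in a thin collar so that each outer boundary is mean-convex, and minimize area in the homology class of $S$. Some component $\Sigma_j$ of the minimizer has nonzero intersection number with $\gamma$. It is a two-sided stable minimal surface of area at most $\Area(S)$.

All $\Sigma_j$ meet a fixed compact set. For the loop this is clear. For the ray, $\Sigma_j$ bounds a compact region containing $S$, and its volume is bounded by Lemma \ref{finite mass}.

By the curvature estimates for stable minimal surfaces \cite{Sch83}, a pointed subsequence converges to a complete stable minimal surface of finite area. By the Gromov--Lawson theorem, the limit is compact. So for large $j$, $\Sigma_j$ is a minimal sphere for $\hat g$.

Cut along this sphere, and in the second case discard the compact piece. The first operation lowers $b_1$. The second lowers the number of nonspherical boundary components and creates no nonseparating surface. After finitely many steps, all boundary components are spheres and all closed two-sided surfaces separate. Capping off with discs shows that two-sided surfaces with boundary separate too. We have obtained an exterior manifold $(M'',\hat g)$ with $\miso<2m$.

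\emph{Step 4: conclusion.} Proposition \ref{charts}(2) gives a chart $(U,\uu,F)$ on $(M'',\hat g)$. Let $\chi$ be a fixed cutoff, equal to $1$ on $\mathscr E_{t_1}$ and supported in $\mathscr E_{t_1+1}$. Put $\lambda:=2\chi\log(1+\tau v)$ and $g':=e^{-2\lambda}\hat g$. Then $g'=g$ over $\mathscr E_{t_1}$.

If $\tau$ was chosen small, then $\lambda$ is uniformly small and has energy at most $m$. Its positive superlevel sets have finite volume. Applying \eqref{chart sob} to $[2\lambda/\eps-1][3-4F]$, and using (C3), gives
$$\Vol(U\cap\{\lambda\ge\eps\})\le C(m/\eps^2)^3.$$
So $F':=F+10\lambda$ and $\uu|_{\{F'<1\}}$ form a chart of mass $Cm$ for $g'$. Proposition \ref{excision} gives a domain $W$ in the interior of $M''$ with $\Vol(M''\setminus W)<\infty$.

The set $W\setminus\mathscr E$ is compact. By the first inequality in \eqref{chart sob},
$$\Vol(W\setminus\mathscr E)\le C\big(m^2+\Area(\partial\mathscr E)\big)^{3/2}.$$
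By (3) and (4), every $\hat d$-ball of radius $t_1$ in $W$ has volume at least $ct_1^3$. For large $C_0$, every such ball therefore meets $\mathscr E$. So $W$ lies over $\mathscr E_{t_1}$, where $g'=g$. The natural map $M''\to M$ is proper and is injective on the interior. Hence $W$ is a closed domain of $(M,g)$, and $Z:=M\setminus W$ has all the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sequences}]
Take $\eps=m_i^{1/13}$ in (3) and (4), and consider the maps $\uu_i-\uu_i(x_i)$. By (3), their distortion on balls of fixed radius tends to $0$. By (4), the pushforward measures converge to Lebesgue measure in total variation on bounded sets. In particular the images become dense in bounded sets. This is pointed measured Gromov--Hausdorff convergence.
\end{proof}

\end{document}
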